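\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Long-Range Order for the Three-State Potts Antiferromagnet]{Long-Range Order for the Square Lattice Three-State Potts Antiferromagnet in Any Nonzero Field}
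\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-state antiferromagnetic Potts model on $\Z^2$ has a phase transition at positive temperature in every nonzero uniform external field, however weak and in whatever direction. For a field of strength $\Delta \le 1$, the symmetry between the two sublattices is broken once the inverse temperature exceeds $18 \log (1/\Delta) + C$, where $C$ is an absolute constant.

The model is not known to be integrable at positive temperature. We apply fusion to an elliptic face model to control its zero temperature transfer matrix on a cylinder, up to exponentially small errors. Reflection positivity then converts these estimates, for one cylinder of fixed circumference, into a Peierls bound in the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deciding whether a spin system with exponentially many ground states orders at low temperature is an old problem in statistical mechanics, and antiferromagnetic Potts models are its standard examples. The purpose of this paper is to answer this question for the three-state model on the square lattice, in the presence of an arbitrary nonzero external field.

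Without a field, this model is on the border between order and disorder. Its ground states are the proper three-colorings of $\Z^2$. These are equivalent to square ice \cite{Lieb}, whose height function is delocalized \cite{CPST} with logarithmic variance \cite{DHLRR}. The model is expected to be critical at zero temperature and disordered at every positive one \cite{Bax82, CJS}.

A field should change this picture. Baxter \cite{Bax70} used the Bethe ansatz to evaluate the free energy of proper three-colorings whose colors carry different activities, and he found a singularity only where the activities coincide. This suggests that an arbitrarily weak field orders the system, and one expects the order to persist at low temperature. A numerical study of the phase diagram in a field goes back to R\'acz and Vicsek \cite{RV}.

Existing proofs of order for Potts antiferromagnets rely on a large parameter or on a favorable geometry. Feldheim and Spinka \cite{FS} treated the three-state model in high dimensions, and Peled and Spinka \cite{PS} treated a general class of high-dimensional systems that includes Potts antiferromagnets in a field. In two dimensions, Koteck\'y, Salas, and Sokal \cite{KSS} and Koteck\'y, Sokal, and Swart \cite{KSW} established order on lattices, such as the diced lattice, whose sublattices are inequivalent. On $\Z^2$, a strong field brings the model close to an Ising antiferromagnet or a dense hard-core gas, where contour arguments apply. A weak field instead leaves it close to a critical point. In that regime we are not aware of a previous proof of order.

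We define the model in Section \ref{Model}, state our results in Section \ref{Results}, and describe the proof in Section \ref{Outline}.

\subsection{The Model} \label{Model}

Fix an inverse temperature $\beta \in (0, \infty)$ and a \emph{field} $h = (h_0, h_1, h_2) \in \R^3$. A \emph{coloring} $\sigma$ of a graph assigns an element of $\Z_3$ to each vertex. It is \emph{proper} if adjacent vertices receive different colors. On a finite graph, the \emph{three-state Potts antiferromagnet} gives $\sigma$ probability proportional to
\begin{equation} \label{weight}
\exp \bigg( \sum_{x} h_{\sigma (x)} - \beta \sum_{\{x, y\}} \mathbf{1}_{\sigma (x) = \sigma (y)} \bigg),
\end{equation}
where the sums range over vertices and edges, respectively. Gibbs measures on $\Z^2$ are defined from \eqref{weight} through the Dobrushin-Lanford-Ruelle (DLR) equations, and a translation-invariant one always exists. Adding a constant to $h$ has no effect, so we measure the strength of the field by
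\[ \Delta = \max_a h_a - \min_a h_a. \]

We write $|x| = x_1 + x_2$ for $x = (x_1, x_2) \in \Z^2$, and we call $x$ even or odd according to the parity of $|x|$. The weight \eqref{weight} does not distinguish even sites from odd ones. The following local observable will detect that this symmetry is broken.

\begin{definition} \label{taudef}
Fix $\ell \in \Z_{> 0}$ and $c \in \R$. For $x \in \Z^2$, let $S_x = \{ x + (0, t) : 0 \le t \le \ell \}$. If $\sigma$ is not proper on the segment $S_x$, set $\tau_x = 0$. Otherwise there is a function $H \colon S_x \to \Z$ with increments $\pm 1$ such that $H (y) \equiv \sigma (y) \pmod 3$ and $H (y) \equiv |y| \pmod 2$. It is unique up to adding a multiple of $6$. Let $\overline{H}_x$ be its average over $S_x$, and set
\[
\tau_x = \begin{cases} 1 & \text{if } \dist (\overline{H}_x - c, 6 \Z) < 1, \\ -1 & \text{if } \dist (\overline{H}_x - c - 3, 6 \Z) < 1, \\ 0 & \text{otherwise.} \end{cases}
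\]
\end{definition}

An odd translation changes $H$ by $3$ modulo $6$. Therefore,
\begin{equation} \label{taushift}
\tau_{x + y} (\sigma) = (-1)^{|y|} \tau_x \big( \sigma (\cdot + y) \big).
\end{equation}

\subsection{Results} \label{Results}

Our main result states that $\tau$ has long-range order. Below, $\log^+ t = \max \{ \log t, 0 \}$.

\begin{thm} \label{main}
There is an absolute constant $C$ such that the following holds. For any field $h$ with $\Delta > 0$, there exist $\ell \le C \max \{ 1, \Delta^{-6} \}$ and $c \in \R$, depending only on $h$, such that if
\begin{equation} \label{betacondition}
\beta \ge 2 \Delta + 18 \log^+ (1 / \Delta) + C,
\end{equation}
then every translation-invariant Gibbs measure $\nu$ satisfies
\[ \nu [\tau_x \tau_y = 1] \ge \frac{3}{4} \qquad \text{for all } x, y \in \Z^2. \]
\end{thm}

\begin{cor} \label{phases}
Assume $\Delta > 0$ and \eqref{betacondition}. Then every translation-invariant Gibbs measure equals $\frac{1}{2} (\nu^+ + \nu^-)$ for some mutually singular Gibbs measures $\nu^+$ and $\nu^-$, which are preserved by even translations and exchanged by odd ones. In particular, the Gibbs measure is not unique.
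\end{cor}

Dobrushin's criterion \cite[Chapter 8]{Geo} gives uniqueness for small $\beta$. So, for each $h$ with $\Delta > 0$, there is a phase transition at positive temperature.

\begin{rem}
For a weak field, \eqref{betacondition} allows temperatures of order $1 / \log (1 / \Delta)$, which exceed any positive power of $\Delta$. We have not optimized the constant $18$. For a strong field, a term linear in $\Delta$ is necessary. Indeed, if $h = (\Delta, 0, 0)$, then each site has color $0$ with conditional probability at least $1 - 2 e^{4 \beta - \Delta}$, so Dobrushin's criterion holds when $\Delta > 4 \beta + \log 8$.
\end{rem}

\begin{rem}
We do not show that $\nu^{\pm}$ are extremal, or that they can be distinguished by the color of a single site. We also make no claim about the case $\Delta = 0$.
\end{rem}

\subsection{Outline} \label{Outline}

At zero temperature, the transfer matrix of \eqref{weight} belongs to a commuting family. This family comes from Baxter's elliptic solid-on-solid model \cite{Bax73, ABF}, in the cyclic form of Pearce-Seaton \cite{PeS} and Kuniba-Yajima \cite{KY}; see also \cite{Ros} for its relation to three-colorings. The two degrees of freedom of the field become the elliptic nome and the dynamical parameter. The proof then has four parts.

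The first is algebraic. By the fusion procedure \cite{KRS, DJKMO}, the product of two suitably shifted transfer matrices is a scalar plus a fused transfer matrix. The inversion relation method \cite{Str, Baxbook} computes free energies by neglecting the fused term and assuming that the leading eigenvalue has no zeros in a strip. In Section \ref{Transfer} we bound the fused term in operator norm, and we show that it is exponentially small in the circumference of the cylinder.

The second is spectral. In Section \ref{Eigenvalues} we deduce that each eigenvalue either has an explicit modulus, up to an exponentially small error, or is smaller by a fixed factor. The explicit modulus does not depend on the dynamical parameter, nor on a twist coupled to the height. This yields a spectral gap, and it shows that the height barely diffuses along the cylinder. Consequently, in Section \ref{Heights}, local averages of the height concentrate near one coset of $3 \Z$. That bounded fluctuations force translation symmetry to break is a familiar principle in one dimension \cite{LSM, AGL}.

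The third, in Section \ref{Defects}, bounds the effect of monochromatic edges on the transfer matrix.

The fourth, in Section \ref{Order}, passes to the plane through chessboard estimates \cite{FILS}. Reflection positivity bounds a partition function on a large torus by a power of one on a thin torus; comparisons of this type appear, for instance, in \cite{TY}. Here the comparison loses almost nothing, because the finite-size correction to the free energy is exponentially small.

\section{Preliminaries}

This section fixes our notation and recalls the facts we need about theta functions and reflection positivity.

\subsection{Notation}

For distinct $a, b \in \Z_3$, let $\xi (a, b) \in \{ -1, 1 \}$ be congruent to $b - a$ modulo $3$. We write $\| \cdot \|$ for the Euclidean operator norm of a matrix, and for the $L^2$ norm of a random variable. The former is monotone in the entries on nonnegative matrices. Throughout,
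\[ \lambda = \frac{2 \pi}{3}; \qquad \mu = \frac{\pi}{3}; \qquad z_a = \exp \Big( h_a - \frac{h_0 + h_1 + h_2}{3} \Big). \]
Thus $z_0 z_1 z_2 = 1$ and $\max_a z_a \le e^{2 \Delta / 3}$.

\subsection{Theta Functions} \label{Theta}

For a nome $p = e^{-\eps} \in (0, 1)$, let
\[
\theta_1 (u) = 2 \sum_{k \ge 0} (-1)^k p^{(k + 1/2)^2} \sin \big( (2k + 1) u \big); \qquad \theta_4 (u) = \prod_{k \ge 1} (1 - p^{2k}) (1 - 2 p^{2k - 1} \cos 2u + p^{4k - 2}).
\]
We use the following standard facts \cite[Chapter 21]{WW}. The function $\theta_1$ is odd and $\pi$-antiperiodic, with zero set $\pi \Z + \ii \eps \Z$. The function $\theta_4$ is even and $\pi$-periodic, and it is positive and increasing on $[0, \pi / 2]$. Both satisfy
\begin{equation} \label{quasi}
\theta (u + \ii \eps) = - e^{\eps - 2 \ii u} \theta (u).
\end{equation}
Poisson summation gives
\begin{equation} \label{poisson}
\theta_1 (u) = \sqrt{\frac{\pi}{\eps}} \sum_{k \in \Z} (-1)^k e^{- (u - \pi k - \pi / 2)^2 / \eps}; \qquad \theta_4 (u) = \sqrt{\frac{\pi}{\eps}} \sum_{k \in \Z} e^{- (u - \pi k - \pi / 2)^2 / \eps}.
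\end{equation}

Given a \emph{dynamical parameter} $w \in \R$, set $w_a = w + a \lambda \in \R / 2 \pi \Z$ and $s_a = \theta_4 (w_a) > 0$ for $a \in \Z_3$. The next lemma shows that every field arises from some pair $(p, w)$.

\begin{lem} \label{parameters}
If $\Delta > 0$, then there exist $p \in (0, 1)$ and $w \in \R$ such that
\begin{equation} \label{zs}
z_a = s_0 s_1 s_2 \, s_a^{-3} \qquad \text{for each } a \in \Z_3.
\end{equation}
Moreover, $p \ge \min \{ 1, \Delta \} / 24$.
\end{lem}

\begin{proof}
The substitutions $w \mapsto w + \lambda$ and $w \mapsto -w$ generate all permutations of the $s_a$, so we may assume $z_0 \ge z_1 \ge z_2$. For $w \in [0, \pi / 6]$, we have
\[ s_0 = \theta_4 (w) \le s_1 = \theta_4 (\pi / 3 - w) \le s_2 = \theta_4 (\pi / 3 + w). \]
Put $f_1 = \log (s_1 / s_0)$ and $f_2 = \log (s_2 / s_1)$. We must solve $(f_1, f_2) = (A_1, A_2)$, for given $A_1, A_2 \ge 0$ with sum $\Delta / 3$.

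The function $f_1 + f_2 - \Delta / 3$ is negative at $p = 0$. It is positive for all $w$ when $p$ is close to $1$, since $s_2 / s_0 \ge \theta_4 (\pi / 3) / \theta_4 (\pi / 6)$, which diverges by \eqref{poisson}. The function $A_2 f_1 - A_1 f_2$ is nonnegative at $w = 0$, where $f_2 = 0$. It is nonpositive at $w = \pi / 6$, where $f_1 = 0$. By the Poincar\'e-Miranda theorem these two functions have a common zero, and there $(f_1, f_2) = (A_1, A_2)$.

If $p \le 1/2$, then
\[ \frac{\Delta}{3} \le \log \frac{\theta_4 (\pi / 2)}{\theta_4 (0)} = 2 \sum_{k \ge 1} \log \frac{1 + p^{2k - 1}}{1 - p^{2k - 1}} \le 8 p. \]
This gives the last statement.
\end{proof}

Next, define the even function
\[ \varrho (u) = \frac{\theta_1 (\lambda + u) \theta_1 (\lambda - u)}{\theta_1 (\lambda)^2}. \]
It has no zeros in $|\Re u| < \pi / 3$, and it is positive on $\ii \R$. By \eqref{quasi}, the function $\frac{1}{2} \log \varrho (\ii v) - v^2 / \eps$ of $v \in \R$ is $\eps$-periodic. Let $U_0$ be the bounded harmonic function on the strip $\mathbb{S} = \{ 0 \le \Re u \le \lambda \}$ that takes this value at both $\ii v$ and $\lambda + \ii v$. Set
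\[ U (u) = U_0 (u) - \eps^{-1} \Re (u^2 - \lambda u); \qquad \kappa = e^{U (\mu)}. \]
Then
\begin{equation} \label{Uproperties}
U (\ii v) = U (\lambda + \ii v) = \tfrac{1}{2} \log \varrho (\ii v); \qquad U (u + \ii \eps) = U (u) + \eps + 2 \Im u.
\end{equation}
The number $\kappa$ depends continuously on $p$, and it does not depend on $w$. By \eqref{poisson}, $U_0$ tends to $0$ uniformly as $p$ tends to $1$. In that limit, we therefore have
\begin{equation} \label{kappalimit}
\kappa = \big( 1 + o (1) \big) e^{\pi^2 / (9 \eps)}.
\end{equation}

We will also twice use the elementary bound
\begin{equation} \label{tan}
\big| \tan (r + \ii v) \big| = \bigg( \frac{\cosh 2v - \cos 2r}{\cosh 2v + \cos 2r} \bigg)^{1/2} \le \exp \Big( - \frac{\cos 2r}{\cosh 2v} \Big), \qquad |r| \le \frac{\pi}{4}, \quad v \in \R.
\end{equation}

\subsection{The Chessboard Estimate}

Let $n, m \ge 2$ and $K, M \ge 1$ be integers. Let $\PP_{\mathbb{T}}$ be the measure \eqref{weight} on the torus $\mathbb{T} = \Z_{2nK} \times \Z_{2mM}$. Like any symmetric nearest-neighbor model, it is reflection positive with respect to horizontal and vertical lines of sites.

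Reflections in the lines $x_1 \in n \Z$ and $x_2 \in m \Z$ map the block $[0, n] \times [0, m]$ onto $4KM$ blocks. If $\cB$ is an event depending only on this block, let $\cB^*$ be the intersection of its $4KM$ reflected copies, and let $\cB + x$ be its translate by $x$. The following is a special case of the chessboard estimate of Fr\"ohlich, Israel, Lieb, and Simon; see also \cite{Bis, HP}.

\begin{prop}[\cite{FILS}] \label{chessboard}
For any $x^{(1)}, \ldots, x^{(r)} \in 2n \Z \times 2m \Z$ that are distinct in $\mathbb{T}$,
\[ \PP_{\mathbb{T}} \bigg[ \bigcap_{i = 1}^r (\cB + x^{(i)}) \bigg] \le \PP_{\mathbb{T}} [\cB^*]^{r / (4KM)}. \]
\end{prop}

\section{Elliptic Transfer Matrices} \label{Transfer}

In Section \ref{Faces} we recall the elliptic face weights, and in Section \ref{Commuting} we form their transfer matrices. We then bound the fused transfer matrix in Section \ref{Fusion}. Throughout, $p \in (0, 1)$ and $w \in \R$ are arbitrary, and the $z_a$ are given by \eqref{zs}.

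\subsection{Face Weights} \label{Faces}

For colors $a, b, c, d$ listed in cyclic order around a face, define $W (a, b, c, d \mid u)$ by
\begin{equation} \label{W}
\begin{gathered}
W (a \pm 1, a, a \mp 1, a \mid u) = \frac{\theta_1 (\lambda - u)}{\theta_1 (\lambda)}; \qquad W (a, a \pm 1, a, a \mp 1 \mid u) = \frac{\theta_1 (u)}{\theta_1 (\lambda)} \frac{\sqrt{s_{a - 1} s_{a + 1}}}{s_a}; \\
W (a, a \pm 1, a, a \pm 1 \mid u) = \frac{\theta_4 (w_a \pm u)}{s_a}.
\end{gathered}
\end{equation}
These three types exhaust the proper faces, and we set $W = 0$ on the others. The weight is unchanged on swapping $a$ with $c$, or $b$ with $d$.

Let $\mathcal{P}_k$ be the Hilbert space whose orthonormal basis consists of the proper paths $(a_0, \ldots, a_k) \in \Z_3^{k + 1}$. For $0 < j < k$, let $R_j (u)$ be the operator that replaces $a_j$ by $a_j'$ with coefficient $W (a_{j - 1}, a_j, a_{j + 1}, a_j' \mid u)$. Then $R_j (0) = \Id$ and $R_j (u)^* = R_j (\bar{u})$.

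The weights \eqref{W} are those of the cyclic solid-on-solid model with three heights and crossing parameter $2 \pi / 3$. The only results about them that we quote are the Yang-Baxter equation and the inversion relation.

\begin{prop}[\cite{Bax73, ABF, PeS, KY}]
For all $u, u' \in \mathbb{C}$,
\begin{gather}
R_j (u) R_{j + 1} (u + u') R_j (u') = R_{j + 1} (u') R_j (u + u') R_{j + 1} (u); \label{YBE} \\
R_j (u) R_j (-u) = \varrho (u) \Id. \label{inversion}
\end{gather}
\end{prop}

In particular, $\varrho (\ii v)^{-1/2} R_j (\ii v)$ is unitary for real $v$. The remaining properties we need follow from inspecting \eqref{W}.

\begin{lem}
For any proper face $(a, b, c, d)$,
\begin{gather}
W (a, b, c, d \mid \lambda - u) = \Big( \frac{s_b s_d}{s_a s_c} \Big)^{1/2} W (b, c, d, a \mid u); \label{crossing} \\
W (a, b, c, d \mid \mu) = (z_a z_c)^{1/3} (z_b z_d)^{1/6}. \label{Wmu}
\end{gather}
For any proper face $(b, a, a', b')$, write $\xi = \xi (a, b)$ and $\xi' = \xi (a', b')$. Then
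\begin{gather}
W (b, a, a', b' \mid u + \pi) = - \xi \xi' \, W (b, a, a', b' \mid u); \label{Wpi} \\
W (b, a, a', b' \mid u + \ii \eps) = - e^{\eps - 2 \ii u + \ii \lambda} e^{\ii \xi w_a - \ii \xi' w_{a'}} W (b, a, a', b' \mid u). \label{Weps}
\end{gather}
\end{lem}

\begin{proof}
Identity \eqref{crossing} exchanges the first two types in \eqref{W}. For the third type, it follows from $w_a \pm \lambda = w_{a \pm 1}$.

Since $\theta_1 (\mu) = \theta_1 (\lambda)$ and $\theta_4 (w_a \pm \mu) = s_{a \mp 1}$, the three weights at $u = \mu$ are
\begin{equation} \label{threeweights}
1; \qquad \sqrt{s_{a - 1} s_{a + 1}} / s_a; \qquad s_{a \mp 1} / s_a.
\end{equation}
These agree with \eqref{Wmu}, by \eqref{zs}.

For the first two types $\xi' = \xi$, and for the third $\xi' = - \xi$. This gives \eqref{Wpi}. Finally, for the three types the factor $e^{\ii \xi w_a - \ii \xi' w_{a'}}$ equals $e^{\ii \lambda}$, $e^{- \ii \lambda}$, and $e^{2 \ii \xi w_b - \ii \lambda}$. The corresponding weights are constant multiples of $\theta_1 (u - \lambda)$, $\theta_1 (u)$, and $\theta_4 (u - \xi w_b)$. So \eqref{Weps} follows from \eqref{quasi}.
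\end{proof}

\subsection{The Commuting Family} \label{Commuting}

Fix an even integer $N \ge 4$. A \emph{row} is a coloring of the cycle $\Z_N$. For a \emph{twist} $\alpha \in \R$ and proper rows $X = (a_j)$ and $X' = (b_j)$, set
\[ T_{\alpha} (u) (X', X) = e^{\ii \alpha \xi (a_0, b_0)} \prod_{j \in \Z_N} W (b_j, a_j, a_{j + 1}, b_{j + 1} \mid u). \]
We abbreviate $T = T_0 (\mu)$. By \eqref{Wmu},
\begin{equation} \label{Tcolor}
T (X', X) = \prod_{j \in \Z_N} (z_{a_j} z_{b_j})^{1/2} \mathbf{1}_{a_j \ne b_j},
\end{equation}
so $T$ is the zero temperature transfer matrix of \eqref{weight}.

The factors in \eqref{crossing}, \eqref{Wpi}, and \eqref{Weps} that depend on the colors telescope around the cycle. Hence,
\begin{equation} \label{Tsymmetry}
T_{\alpha} (u)^* = T_{\alpha} (\lambda - \bar{u}); \qquad T_{\alpha} (u + \pi) = T_{\alpha} (u); \qquad T_{\alpha} (u + \ii \eps) = e^{N (\eps - 2 \ii u + \ii \lambda)} T_{\alpha} (u).
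\end{equation}

Let us express a product of two transfer matrices as a trace. Fix proper rows $X = (a_j)$ and $X'' = (c_j)$. Let $E_j$ be the span of the proper paths $(c_j, b, a_j)$, which we index by $b$. Its dimension is $2$ if $c_j = a_j$, and $1$ otherwise. Define $L_j (u, u') \colon E_j \to E_{j + 1}$ by
\[ L_j (u, u') (b', b) = W (b, a_j, a_{j + 1}, b' \mid u) \, W (c_j, b, b', c_{j + 1} \mid u'). \]
This is the coefficient with which $R_1 (u') R_2 (u)$ maps $(c_j, b, a_j, a_{j + 1})$ to $(c_j, c_{j + 1}, b', a_{j + 1})$. We have
\begin{equation} \label{trace}
\big( T_{\alpha} (u') T_{\alpha} (u) \big) (X'', X) = e^{\ii \alpha d} \Tr \big( L_{N - 1} (u, u') \cdots L_0 (u, u') \big),
\end{equation}
where $d \in \{ -2, 0, 2 \}$ is congruent to $c_0 - a_0$ modulo $3$.

Let $r_j (u)$ be the restriction of $R_1 (u)$ to $E_j$. Then \eqref{YBE} states that
\begin{equation} \label{intertwine}
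L_j (u, u') \, r_j (u - u') = r_{j + 1} (u - u') \, L_j (u', u).
\end{equation}
The $r_j (u - u')$ are generically invertible, so \eqref{trace} is symmetric in $u$ and $u'$. Thus, for fixed $\alpha$, the matrices $T_{\alpha} (u)$ commute. By \eqref{Tsymmetry} this family is closed under taking adjoints, so it has an orthonormal eigenbasis that does not depend on $u$.

\subsection{Fusion} \label{Fusion}

Define
\[ D (u) = T_{\alpha} (u + \lambda) T_{\alpha} (u) - \varrho (u)^N \Id. \]
We will identify $D$ with a fused transfer matrix. Its weights vanish at $u = 0$, and they are unitary up to a scalar on the line $\Re u = \pi / 6$.

\begin{prop} \label{fusion}
The entries of $D (u)$ vanish to order at least $N$ at $u = 0$. Furthermore, if $|\Re u| = \pi / 6$, then $\| D (u) \| \le 3 |\varrho (u)|^N$.
\end{prop}

\begin{proof}
Since $T_{\alpha} (u + \lambda) = T_{\alpha} (u - \mu)$, we apply \eqref{trace} with $u' = u - \mu$. Write $L_j = L_j (u, u - \mu)$.

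By \eqref{threeweights}, each $r_j (\mu)$ is positive semidefinite of rank one. Let $e_j$ be the positive unit vector in its range; it depends only on $(c_j, a_j)$. If $c_j = a_j$, then the kernel of $r_j (\mu)$ is spanned by the vector $f_j (b) = \xi (a_j, b) \sqrt{s_b}$.

By \eqref{intertwine}, $L_j$ maps $\mathbb{C} e_j$ into $\mathbb{C} e_{j + 1}$. So the trace in \eqref{trace} is the sum of $\prod_j \langle e_{j + 1}, L_j e_j \rangle$ and the trace of the map induced on the quotients $E_j / \mathbb{C} e_j$. The latter vanishes unless $X'' = X$, since otherwise one of the quotients is zero.

Suppose that $X'' = X$, and write $a = a_j$ and $a' = a_{j + 1}$. By \eqref{Wpi} and \eqref{crossing},
\[ W (a, b, b', a' \mid u - \mu) = - \xi (a, b) \xi (a', b') \Big( \frac{s_b s_{a'}}{s_a s_{b'}} \Big)^{1/2} W (b, b', a', a \mid -u). \]
Together with \eqref{inversion}, this gives
\[ \sum_{b'} f_{j + 1} (b') L_j (b', b) = - \varrho (u) \Big( \frac{s_{a'}}{s_a} \Big)^{1/2} f_j (b). \]
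The trace on the quotients is therefore $\varrho (u)^N$. Since $d = 0$ when $X'' = X$, we conclude that, for all $X$ and $X''$,
\begin{equation} \label{Dfused}
D (u) (X'', X) = e^{\ii \alpha d} \prod_{j \in \Z_N} \langle e_{j + 1}, L_j e_j \rangle.
\end{equation}
At $u = 0$ we have $R_1 (u - \mu) R_2 (u) = R_1 (- \mu)$. This operator annihilates the range of $R_1 (\mu)$, because $\varrho (\mu) = 0$. So each of the $N$ factors in \eqref{Dfused} vanishes at $u = 0$, which proves the first statement.

Now let $\Re u = \pi / 6$, so that $\bar{u} = \mu - u$. On $\mathcal{P}_{N + 2}$, set $G_j = R_j (u - \mu) R_{j + 1} (u)$ for $1 \le j \le N$. Then $G_j^* = R_{j + 1} (\mu - u) R_j (-u)$. By \eqref{YBE} and \eqref{inversion},
\[ G_j R_j (\mu) G_j^* = R_{j + 1} (\mu) R_j (u) R_{j + 1} (u - \mu) G_j^* = |\varrho (u)|^2 R_{j + 1} (\mu). \]
Hence $G = G_N \cdots G_1$ satisfies $G R_1 (\mu) G^* = |\varrho (u)|^{2N} R_{N + 1} (\mu)$. Define
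\[ V = R_{N + 1} (\mu)^{-1/2} \, G \, R_1 (\mu)^{1/2}, \]
where the negative power is taken to be zero on the kernel. Then $V V^*$ is $|\varrho (u)|^{2N}$ times an orthogonal projection, so $\| V \| \le |\varrho (u)|^N$.

Fix $d \in \{ -2, 0, 2 \}$. For a proper row $X = (a_j)$, set $c_0 = a_0 + d$ and define $I_d X$ as below. For a proper row $X'' = (c_j)$, set $a_0 = c_0 - d$ and define $J_d X''$ as below:
\[ I_d X = \sum_b e_0 (b) \, (c_0, b, a_0, \ldots, a_{N - 1}, a_0); \qquad J_d X'' = \sum_b e_0 (b) \, (c_0, \ldots, c_{N - 1}, c_0, b, a_0). \]
Both maps are isometries into $\mathcal{P}_{N + 2}$.

The operator $V$ fixes the endpoints of a path. So the $(X'', X)$ entry of $J_d^* V I_d$ vanishes unless the initial colors of these two rows satisfy $c_0 - a_0 \equiv d$. In that case, $I_d X$ and $J_d X''$ are eigenvectors of $R_1 (\mu)$ and $R_{N + 1} (\mu)$, respectively, with the same positive eigenvalue. The entry then equals
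\[ \langle J_d X'', G I_d X \rangle = \langle e_0, L_{N - 1} \cdots L_0 e_0 \rangle = \prod_{j \in \Z_N} \langle e_{j + 1}, L_j e_j \rangle. \]
By \eqref{Dfused}, it follows that $D (u) = \sum_d e^{\ii \alpha d} J_d^* V I_d$, and so $\| D (u) \| \le 3 |\varrho (u)|^N$. The case $\Re u = - \pi / 6$ follows, since $D (u)^* = D (- \bar{u})$ by \eqref{Tsymmetry}.
\end{proof}

The following two quantities will govern all of our estimates:
\begin{equation} \label{deltagamma}
\delta = 3 \exp \Big( - \frac{N p^{3/2}}{2} \Big); \qquad \gamma = \frac{p^{3/4}}{8}.
\end{equation}

\begin{cor} \label{small}
If $|\Re u| \le \pi / 9$, then $\| D (u) \| \le \delta |\varrho (u)|^N$.
\end{cor}

\begin{proof}
The function $Y = \varrho^{-N} D$ is holomorphic on the strip $|\Re u| \le \pi / 6$. It is $\ii \eps$-periodic by \eqref{quasi} and \eqref{Tsymmetry}, and hence bounded. In this strip, $\tan (3u / 2)$ has only a simple zero at $0$. Its modulus is $1$ on the boundary and tends to $1$ at infinity.

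By Proposition \ref{fusion} and the Phragm\'en-Lindel\"of principle, $\| Y (u) \| \le 3 |\tan (3u / 2)|^N$. By periodicity, we may assume $|\Im u| \le \eps / 2$. If also $|\Re u| \le \pi / 9$, then \eqref{tan} gives $|\tan (3u / 2)| \le \exp (- p^{3/2} / 2)$.
\end{proof}

\section{The Model on a Cylinder} \label{Cylinder}

We now draw consequences from Corollary \ref{small}. Section \ref{Eigenvalues} concerns the spectrum of $T$, Section \ref{Heights} the height function, and Section \ref{Defects} positive temperature. Throughout this section, we assume that $N$ is large enough that
\begin{equation} \label{largeN}
\delta \le \gamma / 2.
\end{equation}
In particular, $\delta \le 1/16$. Observe that \eqref{largeN} remains true if $N$ or $p$ is increased.

\subsection{Eigenvalues} \label{Eigenvalues}

The matrix $T_{\alpha} (\mu)$ is Hermitian, by \eqref{Tsymmetry}. Its eigenvalues satisfy the following dichotomy.

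\begin{prop} \label{dichotomy}
For any $w, \alpha \in \R$, the modulus of each eigenvalue of $\kappa^{-N} T_{\alpha} (\mu)$ either lies in $[e^{- \delta}, e^{\delta}]$ or is at most $e^{\delta - 4 \gamma}$.
\end{prop}

\begin{proof}
Let $\Lambda (u)$ be the eigenvalue of $T_{\alpha} (u)$ on a common eigenvector; it is an entire function. By Corollary \ref{small},
\begin{equation} \label{functional}
\big| \varrho (u)^{-N} \Lambda (u) \Lambda (u + \lambda) - 1 \big| \le \delta \qquad \text{for } |\Re u| \le \pi / 9.
\end{equation}
Hence any zero $u_0 \in \mathbb{S}$ of $\Lambda$ satisfies $|\Re u_0 - \mu| \le 2 \pi / 9$.

Consider the subharmonic function $\phi = \log |\Lambda| - N U$ on $\mathbb{S}$. It is $\ii \eps$-periodic, by \eqref{Uproperties} and \eqref{Tsymmetry}. Also, \eqref{Tsymmetry} gives $\Lambda (\lambda + \ii v) = \overline{\Lambda (\ii v)}$. So \eqref{functional} and \eqref{Uproperties} imply that $|\phi| \le \delta$ on $\partial \mathbb{S}$.

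If $\Lambda$ has no zero in $\mathbb{S}$, then $\phi$ is harmonic and $|\phi (\mu)| \le \delta$. This is the first alternative.

Otherwise, $\Lambda$ has a zero $u_0 \in \mathbb{S}$ with $|\Im u_0| \le \eps / 2$. Let $g$ be the Green function of $\mathbb{S}$ with pole $u_0$. Then $\phi + g$ is subharmonic and bounded above, so $\phi (\mu) \le \delta - g (\mu)$. By \eqref{tan},
\[ g (\mu) = - \log \Big| \tan \frac{3 (u_0 - \mu)}{4} \Big| \ge \frac{\cos (\pi / 3)}{\cosh (3 \eps / 4)} \ge 4 \gamma. \]
This is the second alternative.
\end{proof}

\begin{prop} \label{gap}
The largest eigenvalue $\Lambda_N$ of $T$ is simple, and $e^{- \delta} \le \kappa^{-N} \Lambda_N \le e^{\delta}$. All other eigenvalues lie in $[- \Lambda_N, (1 - \gamma) \Lambda_N]$.
\end{prop}

\begin{proof}
Keep $N$ and the number $e^{-2 \gamma}$ fixed, and let the parameters $(p', w')$ vary over $[p, 1) \times \R$. By Proposition \ref{dichotomy}, $e^{-2 \gamma}$ is never an eigenvalue of $\kappa^{-N} T$. So the number of eigenvalues that exceed it is constant.

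To evaluate this number, take $w' = \pi / 6$ and let $p' = e^{- \eps'}$ tend to $1$. Then $s_0 = s_1 = \theta_4 (\pi / 6)$ and $s_2 = \theta_4 (\pi / 2)$. By \eqref{poisson} and \eqref{zs},
\[ z_0 = z_1 = \frac{s_2}{s_0} = \big( 1 + o (1) \big) e^{\pi^2 / (9 \eps')}. \]
By \eqref{kappalimit}, $\kappa^{-1} (z_0, z_1, z_2)$ tends to $(1, 1, 0)$. By \eqref{Tcolor}, $\kappa^{-N} T$ therefore converges to the matrix that exchanges the two alternating rows with colors $0$ and $1$, and annihilates all other rows. Its nonzero eigenvalues are $1$ and $-1$.

Thus exactly one eigenvalue of $\kappa^{-N} T$ exceeds $e^{-2 \gamma}$. The statement now follows from Proposition \ref{dichotomy}, the bound $e^{2 \delta - 4 \gamma} \le 1 - \gamma$, and the Perron-Frobenius theorem.
\end{proof}

The product of the two largest $z_a$ is at least $1$, so testing $T$ on alternating rows gives $\Lambda_N \ge 1$. Letting $N$ tend to $\infty$ in Proposition \ref{gap}, we obtain $\kappa \ge 1$.

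\subsection{Rigidity of the Height Function} \label{Heights}

Let $\Omega \ge 0$ be the unit eigenvector of $T$ with eigenvalue $\Lambda_N$. Let $(X_t)_{t \in \Z}$ be the stationary reversible Markov chain on the support of $\Omega$ with
\[ \PP_N [X_0 = X, X_1 = X'] = \Lambda_N^{-1} \Omega (X') T (X', X) \Omega (X). \]
We view it as a random proper coloring $\sigma (j, t) = X_t (j)$ of the cylinder $\Z_N \times \Z$. By Proposition \ref{gap}, every function $f$ satisfies
\begin{equation} \label{poincare}
\big\| f (X_1) - f (X_0) \big\|^2 \ge 2 \gamma \Var f (X_0).
\end{equation}

Write $\xi_t = \xi \big( X_t (0), X_{t + 1} (0) \big)$. Because $\kappa$ does not depend on the twist, this increment is almost a coboundary. The function $\eta$ below plays the role of the corrector of Kipnis and Varadhan \cite{KV}.

\begin{lem} \label{corrector}
Set $\omega = 5 \delta^{1/4} \gamma^{-1/2}$. There is a real function $\eta$ on rows such that
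\[ \E \, \eta (X_0) = 0; \qquad \| \eta (X_0) \| \le 2 \gamma^{-1/2}; \qquad \big\| \xi_0 + \eta (X_1) - \eta (X_0) \big\| \le \omega. \]
\end{lem}

\begin{proof}
Consider the self-adjoint operator $P_{\alpha} \varphi (X) = \E [e^{\ii \alpha \xi_0} \varphi (X_1) \mid X_0 = X]$. No nonzero entry of $T$ connects the support of $\Omega$ to its complement. So the eigenvalues of $P_{\alpha}$ are among those of $\Lambda_N^{-1} T_{\alpha} (\mu)$. The largest is continuous in $\alpha$ and equals $1$ at $\alpha = 0$. By Proposition \ref{dichotomy}, it is at least $e^{-2 \delta}$ for every $\alpha$.

Take $\alpha = \delta^{1/4} \le 1/2$. Let $\varphi$ be a corresponding unit eigenfunction, write $\varphi_t = \varphi (X_t)$, and choose its phase so that $\E \varphi_0 \ge 0$. Then
\[ \| e^{\ii \alpha \xi_0} \varphi_1 - \varphi_0 \| \le \big( 2 - 2 e^{-2 \delta} \big)^{1/2} \le 2 \alpha^2. \]
Hence $\| \varphi_1 - \varphi_0 \| \le 2 \alpha$. By \eqref{poincare},
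\[ \| \varphi_0 - 1 \|^2 = 2 (1 - \E \varphi_0) \le 2 \Var \varphi_0 \le 4 \alpha^2 / \gamma. \]
So $\eta = \alpha^{-1} \Im \varphi$ has the first two properties. For the third, we use the identity
\begin{align*}
\alpha \big( \xi_0 + \eta (X_1) - \eta (X_0) \big) & = \Im (e^{\ii \alpha \xi_0} \varphi_1 - \varphi_0) + \xi_0 (\alpha - \sin \alpha) \\
& \qquad + \xi_0 (1 - \Re \varphi_1) \sin \alpha + (1 - \cos \alpha) \Im \varphi_1.
\end{align*}
The norm of the right side is at most $2 \alpha^2 + \alpha^3 / 6 + 2 \alpha^2 \gamma^{-1/2} + \alpha^2 / 2 \le \alpha \omega$.
\end{proof}

We can now show that the observables $\tau_x$ agree on a block of the cylinder.

\begin{prop} \label{rigid}
Let $n = N / 2$. There exists $c \in \R$ such that, for all $\ell \ge 1$ and $x, y \in [0, n] \times [0, \ell]$,
\[ \PP_N [\tau_x \tau_y \ne 1] \le \frac{16 \omega^2}{\gamma} + 64 \ell^2 \omega^2 + \frac{32 (n + 2 \gamma^{-1/2})^2}{\gamma \ell}. \]
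\end{prop}

\begin{proof}
The four increments $\xi$ around a proper face have a sum that is divisible by $6$, and hence zero. So there is a function $H$ on $[0, n] \times \Z$ with these increments, such that $H (0, 0) \in \{ 0, 2, 4 \}$ is congruent to $\sigma (0, 0)$ modulo $3$. Its restriction to each segment $S_x$ is as in Definition \ref{taudef}. Set
\[ \chi_t = H (0, t) + \eta (X_t). \]
By Lemma \ref{corrector}, $\| \chi_{t + 1} - \chi_t \| \le \omega$.

We first locate $\chi_0$ modulo $3$. The variable $\psi_t = e^{2 \pi \ii \chi_t / 3}$ is a function of $X_t$ alone. So \eqref{poincare} gives $\Var \psi_0 \le (2 \pi \omega / 3)^2 / (2 \gamma)$. Choose $c$ so that $e^{-2 \pi \ii c / 3} \E \psi_0 \ge 0$. Then
\[ \| \psi_0 - e^{2 \pi \ii c / 3} \|^2 = 2 \big( 1 - |\E \psi_0| \big) \le 2 \Var \psi_0. \]
Since $\dist (r, 3 \Z) \le \frac{3}{4} |e^{2 \pi \ii r / 3} - 1|$ for real $r$, it follows that
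\begin{equation} \label{lock}
\big\| \dist (\chi_0 - c, 3 \Z) \big\| \le 2 \omega \gamma^{-1/2}.
\end{equation}

Next we compare $\overline{H}_x$ with $\chi_0$. Since $\Lambda_N$ is simple, $\Omega$ is invariant under the reflections of the cycle. So each horizontal increment of $H$ has mean zero. Therefore, for $0 \le j \le n$, we can write $H (j, t) - \chi_t = f (X_t)$, where $f$ has mean zero and norm at most $n + 2 \gamma^{-1/2}$.

For $\rho \in [-1, 1 - \gamma]$ and $k \ge 1$, we have
\[ \sum_{t, t' = 1}^k \rho^{|t - t'|} = k \frac{1 + \rho}{1 - \rho} - \frac{2 \rho (1 - \rho^k)}{(1 - \rho)^2} \le \frac{2k}{\gamma}. \]
Expand $f$ in the eigenfunctions of the chain and apply Proposition \ref{gap}. This shows that the average of $f (X_t)$ over $\ell + 1$ consecutive times has norm at most $(2 / (\gamma \ell))^{1/2} \| f (X_0) \|$. As $S_x$ lies in the rows $0 \le t \le 2 \ell$, we deduce that
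\begin{equation} \label{average}
\| \overline{H}_x - \chi_0 \| \le 2 \ell \omega + (n + 2 \gamma^{-1/2}) \Big( \frac{2}{\gamma \ell} \Big)^{1/2}.
\end{equation}

Suppose that $|\chi_0 - c - 3k| < 1/2$ for some integer $k$, and that $|\overline{H}_x - \chi_0|$ and $|\overline{H}_y - \chi_0|$ are both less than $1/2$. Then $\tau_x = \tau_y = (-1)^k$. The proposition thus follows from \eqref{lock}, \eqref{average}, and Chebyshev's inequality.
\end{proof}

\subsection{Monochromatic Edges} \label{Defects}

For arbitrary rows $X = (a_j)$ and $X' = (b_j)$, let $m_j$ be the number of monochromatic edges of the face $(b_j, a_j, a_{j + 1}, b_{j + 1})$. Up to a scalar, the symmetric transfer matrix of \eqref{weight} is
\begin{equation} \label{Tbeta}
\cT (X', X) = \prod_{j \in \Z_N} (z_{b_j} z_{a_{j + 1}})^{1/3} (z_{a_j} z_{b_{j + 1}})^{1/6} e^{- \beta m_j / 2}.
\end{equation}
We extend $T$ by zero to improper rows, so that $0 \le T \le \cT$ entrywise.

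\begin{lem} \label{defects}
Set $\zeta = 81 e^{\Delta - \beta / 2}$. If $N \zeta \le 1$, then $\| \cT - T \| \le 4 N \zeta \Lambda_N$.
\end{lem}

\begin{proof}
We first bound an open row of $k \ge 1$ proper faces. Fix colors $a_0 \ne b_0$ and $a_k \ne b_k$. Let $Q (u)$ be the matrix, indexed by $(b_1, \ldots, b_{k - 1})$ and $(a_1, \ldots, a_{k - 1})$, with entries
\[ \prod_{j = 0}^{k - 1} W (b_j, a_j, a_{j + 1}, b_{j + 1} \mid u). \]
This is the coefficient with which $R_k (u) \cdots R_1 (u)$ maps $(b_0, a_0, \ldots, a_k)$ to $(b_0, \ldots, b_k, a_k)$. By unitarity, $\| Q (\ii v) \| \le \varrho (\ii v)^{k/2}$.

By \eqref{crossing}, $Q (\lambda + \ii v)$ is the transpose of a matrix of the same form at $- \ii v$, multiplied by
\[ \Big( \frac{s_{a_0} s_{b_k}}{s_{a_k} s_{b_0}} \Big)^{1/2} \le e^{\Delta / 3}. \]
Thus the subharmonic function $\log \| Q \| - k U$ is at most $\Delta / 3$ on $\partial \mathbb{S}$. It is $\ii \eps$-periodic, by \eqref{Uproperties} and \eqref{Weps}. Hence,
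\begin{equation} \label{openrow}
\| Q (\mu) \| \le e^{\Delta / 3} \kappa^k.
\end{equation}

Now write $\cT = \sum_{J \subseteq \Z_N} \cT_J$, where $\cT_J$ retains the entries whose set of improper faces is $J$. Then $\cT_{\emptyset} = T$. For $J \ne \emptyset$, split $\cT_J$ into at most $81^{|J|}$ terms, according to the colors at the corners of the faces in $J$.

These faces cut the cycle into $|J|$ open rows, which have $N - |J|$ faces in total. By \eqref{Wmu} and \eqref{Tbeta}, each term is a scalar of size at most $e^{(2 \Delta / 3 - \beta / 2) |J|}$ times a tensor product of $|J|$ matrices of the form $Q (\mu)$. (An open row with no faces contributes a matrix unit, which also obeys \eqref{openrow}.) Since $\kappa \ge 1$, we obtain $\| \cT_J \| \le \zeta^{|J|} \kappa^N$. Summing over $J$ and applying Proposition \ref{gap} yields
\[ \| \cT - T \| \le (e^{N \zeta} - 1) e^{\delta} \Lambda_N \le 4 N \zeta \Lambda_N. \qedhere \]
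\end{proof}

\section{Long-Range Order} \label{Order}

In Section \ref{Plane} we transfer estimates for the zero temperature cylinder to the positive temperature plane. We then establish Theorem \ref{main} and Corollary \ref{phases} in Section \ref{Proofs}.

\subsection{From the Cylinder to the Plane} \label{Plane}

The next proposition shows that a local event which is unlikely under $\PP_N$ satisfies a Peierls bound under every translation-invariant Gibbs measure. Its last step is a version of the infinite-volume chessboard estimate of Hadas and Peled \cite{HP} (see also \cite{BK}), for which we include a short argument.

\begin{prop} \label{criterion}
Let $N = 2n$ satisfy \eqref{largeN} and $N \zeta \le 1$, and let $\ell \ge 1$. For an event $\cB$ depending only on the block $[0, n] \times [0, 2 \ell]$, define $\fz > 0$ by
\begin{equation} \label{zdef}
\fz^4 = 3 e^{8 \ell \delta} b, \qquad \text{where} \quad b = 4 \PP_N [\cB] + \frac{8}{\gamma \ell} + e^{16 N \ell \zeta} - 1.
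\end{equation}
Then, for any translation-invariant Gibbs measure $\nu$ and any distinct $x^{(1)}, \ldots, x^{(r)} \in N \Z \times 4 \ell \Z$,
\[ \nu \bigg[ \bigcap_{i = 1}^r (\cB + x^{(i)}) \bigg] \le \fz^r. \]
\end{prop}

\begin{proof}
We begin on the cylinder. The entries of $\cT^{2 \ell}$ and $T^{2 \ell}$ are sums over colorings of $\Z_N \times [0, 2 \ell]$. Let $\mathcal{A}$ and $A$, respectively, be the matrices obtained by restricting these sums to $\cB$. We claim that
\begin{equation} \label{slab}
\| \cT^{\ell} \mathcal{A} \cT^{\ell} \| \le b \Lambda_N^{4 \ell}.
\end{equation}
Separating proper colorings from improper ones gives the entrywise bound
\[ \cT^{\ell} \mathcal{A} \cT^{\ell} \le T^{\ell} A T^{\ell} + (\cT^{4 \ell} - T^{4 \ell}). \]
By Lemma \ref{defects}, the last term has norm at most $(e^{16 N \ell \zeta} - 1) \Lambda_N^{4 \ell}$.

For the first term, put $\widehat{T} = \Lambda_N^{-1} T$ and $\widehat{A} = \Lambda_N^{-2 \ell} A$. Then $\| \widehat{A} \| \le 1$ and $\langle \Omega, \widehat{A} \Omega \rangle = \PP_N [\cB]$. The matrix $\Pi = \widehat{T}^{\ell} (\Id + \widehat{T})$ dominates $\widehat{T}^{\ell}$ entrywise, and $\| \Pi \| \le 2$. For $\rho \in [-1, 1 - \gamma]$ we have $|\rho^{\ell} (1 + \rho)| \le 2 / (\gamma \ell)$. So Proposition \ref{gap} gives $\| \Pi - 2 \Omega \Omega^* \| \le 2 / (\gamma \ell)$. Hence
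\[ \| \widehat{T}^{\ell} \widehat{A} \widehat{T}^{\ell} \| \le \| \Pi \widehat{A} \Pi \| \le 4 \PP_N [\cB] + \frac{8}{\gamma \ell}, \]
which proves \eqref{slab}.

Next consider the torus $\mathbb{T} = \Z_{NK} \times \Z_{4 \ell M}$, with $K \ge 1$ and $M \ge N$. Let $Z_K$ be its partition function, normalized as in \eqref{Tbeta}. Let $Z_K^*$ be the contribution to it from the event $\cB^*$, where the block height is $m = 2 \ell$.

Let $S$ be the matrix, indexed by colorings of the columns $x_1 = 0$ and $x_1 = n$, that sums the weights of the strip between them subject to the $2M$ reflected copies of $\cB$ in that strip. Here the sites and edges of the two boundary columns are counted with the square roots of their weights. Adjacent strips are mirror images, and $S S^*$ is positive semidefinite. Therefore,
\[ Z_K^* = \Tr \big( (S S^*)^K \big) \le \big( \Tr (S S^*) \big)^K = (Z_1^*)^K. \]
To bound $Z_1^*$, we retain only the $M$ constraints $\cB + (0, 4 \ell j)$. By \eqref{slab} and Proposition \ref{gap},
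\[ Z_1^* \le \Tr \big( (\cT^{\ell} \mathcal{A} \cT^{\ell})^M \big) \le 3^N \big( b \, e^{4 \ell \delta} \kappa^{4 \ell N} \big)^M. \]
To bound $Z_K$ from below, we retain only proper colorings and apply Proposition \ref{gap} with circumference $NK$. This gives
\[ Z_K \ge \Lambda_{NK}^{4 \ell M} \ge \big( e^{- \delta} \kappa^{NK} \big)^{4 \ell M}. \]
The powers of $\kappa$ cancel, and we find that $\PP_{\mathbb{T}} [\cB^*]^{1 / (KM)} \le 3 e^{8 \ell \delta} b = \fz^4$.

It remains to pass to $\nu$. Let $\mathcal{F} = \bigcap_i (\cB + x^{(i)})$. Choose a multiple $R$ of $4 \ell N$ such that the $r$ blocks defining $\mathcal{F}$ lie in a square of $R \times R$ sites. For $k \ge 1$ and $s > 0$, set
\[ \Phi = \prod_{y \in \{ 1, \ldots, k \}^2} \big( 1 + s \mathbf{1}_{\mathcal{F} + R y} \big). \]
This depends only on a square of $kR \times kR$ sites, which we embed in the torus $\mathbb{T}$ of side $(k + 2) R$. Expanding the product and applying Proposition \ref{chessboard} to each term gives $\E_{\mathbb{T}} \Phi \le (1 + s \fz^r)^{k^2}$.

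Exactly $4kR$ edges leave the square, so the DLR equations imply $\E_{\nu} \Phi \le e^{8 \beta k R} \, \E_{\mathbb{T}} \Phi$. On the other hand, Jensen's inequality and translation invariance give $\E_{\nu} \Phi \ge (1 + s)^{k^2 \nu [\mathcal{F}]}$. Letting $k$ tend to $\infty$, we obtain
\[ \nu [\mathcal{F}] \log (1 + s) \le \log (1 + s \fz^r). \]
Letting $s$ tend to $0$ proves the proposition.
\end{proof}

\subsection{Proofs of the Main Results} \label{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Take $p$ and $w$ from Lemma \ref{parameters}. Let $C_0 \ge 8$ be a large absolute constant, and set
\[ L = \lceil C_0 / p \rceil; \qquad n = L^2; \qquad N = 2 L^2; \qquad \ell = L^6. \]
Then $C_0 \le L \le 48 C_0 \max \{ 1, \Delta^{-1} \}$. If $C$ is large in terms of $C_0$, then the stated bound on $\ell$ holds, and \eqref{betacondition} implies $\zeta \le L^{-9}$.

By \eqref{deltagamma}, we have $\gamma \ge 1 / L$ and $\delta \le 3 e^{- \sqrt{L}}$. So, for large $C_0$, both \eqref{largeN} and $N \zeta \le 1$ hold. Take $c$ from Proposition \ref{rigid}. For $y \in [0, n] \times [0, \ell]$, the event $\cB_y = \{ \tau_0 \tau_y \ne 1 \}$ depends only on $[0, n] \times [0, 2 \ell]$. That proposition gives $\PP_N [\cB_y] = O (1 / L)$, with an absolute implied constant. The quantities $\ell \delta$, $1 / (\gamma \ell)$, and $N \ell \zeta$ are also $O (1 / L)$. We can therefore fix $C_0$ so that \eqref{zdef} gives
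\[ \fz \le 20^{-16} \qquad \text{for each of the events } \cB_y. \]

Now regard $\Gamma = n \Z \times \ell \Z$ as a square lattice, and call its edge $\{ x, x' \}$ \emph{broken} if $\tau_x \tau_{x'} \ne 1$. By \eqref{taushift}, for $y \in \{ (n, 0), (0, \ell) \}$ the edge $\{ x, x + y \}$ is broken exactly on the event $\cB_y + x$. Divide the edges into $16$ classes, according to $y$ and to the residue of $x$ modulo $N \Z \times 4 \ell \Z$. Among any $k$ edges, at least $k / 16$ belong to one class. By Proposition \ref{criterion} and the translation invariance of $\nu$, any $k$ given edges are all broken with probability at most $20^{-k}$.

Consequently, there is almost surely no infinite dual path that crosses only broken edges. So if two points of $\Gamma$ are not joined by unbroken edges, then one of them is surrounded by a dual circuit that crosses only broken edges. This has probability at most
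\[ 2 \sum_{k \ge 4} k \, 3^k \, 20^{-k} \le \frac{1}{50}. \]

Finally, given $x, y \in \Z^2$, choose $x', y' \in \Gamma$ such that $x - x'$ and $y - y'$ lie in $[0, n] \times [0, \ell]$. By Proposition \ref{criterion} with $r = 1$, each of the events $\tau_x \tau_{x'} \ne 1$ and $\tau_y \tau_{y'} \ne 1$ has probability at most $20^{-16}$. Hence $\nu [\tau_x \tau_y \ne 1] \le 1/50 + 2 \cdot 20^{-16} < 1/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{phases}]
Let $\nu$ be a translation-invariant Gibbs measure. By the ergodic theorem for $2 \Z \times 2 \Z$, the average of $\tau_x$ over $[-k, k]^2$ converges almost surely to a tail-measurable variable $\mathfrak{m}$. By \eqref{taushift}, even translations preserve $\mathfrak{m}$ and odd ones reverse its sign. Theorem \ref{main} gives $\E_{\nu} [\tau_x \tau_y] \ge 1/2$ for all $x$ and $y$, so $\E_{\nu} [\mathfrak{m}^2] \ge 1/2$.

Conditioning a Gibbs measure on a tail event of positive probability produces a Gibbs measure \cite[Theorem 7.7]{Geo}. If $\nu [\mathfrak{m} = 0]$ were positive, then conditioning on this event would give a translation-invariant Gibbs measure that violates the last bound. So $\mathfrak{m} \ne 0$ almost surely, and by translation invariance each sign has probability $1/2$. The measures $\nu^{\pm} = \nu [\, \cdot \mid \pm \mathfrak{m} > 0]$ have the stated properties.
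\end{proof}

\begin{rem}
The ordered phase is stable under further perturbations. Suppose we add to the exponent in \eqref{weight} a term for each face, given by a fixed function of its four colors that is invariant under the horizontal and vertical reflections. A next-nearest-neighbor coupling of either sign is an example. If this function is bounded by $L^{-8}$, then Proposition \ref{chessboard} still applies, and $\PP_{\mathbb{T}} [\cB^*]^{1 / (4KM)}$ changes by a factor of at most $e^4$. So, after increasing $C_0$, Theorem \ref{main} and Corollary \ref{phases} continue to hold.
\end{rem}

\end{document}
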